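\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\pf}{\noindent{\bf Proof.\hspace{2mm}}}
\newcommand{\qed}{\hfill$\diamondsuit$\medskip}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}

\title{A finiteness theorem for the monotonic simplification of closed braids, rectangular diagrams and Legendrian links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exchange moves and destabilizations reduce every closed braid, and every rectangular diagram, of the unknot to the trivial one. For other link types the process can get stuck. Dynnikov and Prasolov conjectured that it gets stuck at only finitely many diagrams or, equivalently, that a link type has only finitely many non-destabilizable Legendrian representatives. We prove this for every hyperbolic link whose exterior contains no incompressible genus one surface with meridional boundary, and we deduce it for every small knot. For these links, exchange moves and destabilizations carry all closed braid representatives, of all braid indices, into one finite set. For an arbitrary hyperbolic link we show that the number of Legendrian representatives with Thurston--Bennequin number at least $-N$ is bounded by a polynomial in $N$.
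\end{abstract}

\section{Introduction.}

\subsection{Preliminaries.}

Let $L\subset S^3$ be an oriented link, presented as the closure of an $n$-braid, and let $U,V$ denote words in $\sigma_1,\dots,\sigma_{n-2}$. A {\em braid isotopy} conjugates the braid, a {\em destabilization} replaces $U\sigma_{n-1}^{\pm1}$ by the $(n-1)$-braid $U$, and an {\em exchange move} interchanges $U\sigma_{n-1}V\sigma_{n-1}^{-1}$ and $U\sigma_{n-1}^{-1}V\sigma_{n-1}$.

Birman and Menasco proved that these moves reduce any closed braid representing an unlink to the trivial one \cite{BM1}. For general links they do not suffice. The Markov Theorem Without Stabilization \cite{BM3} supplies further moves, from a list which depends on the braid index of the starting braid. Menasco \cite{M} showed how to recognize when a closed braid admits a destabilization, an exchange move or an elementary flype. The question addressed here is how far the first two moves will take us. Can a fixed link have closed braid representatives of arbitrarily large index which never destabilize, however many exchange moves are applied?

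The question belongs equally to contact topology. A Legendrian or transverse link in the standard contact $3$-sphere $(S^3,\xi_{std})$ is {\em non-destabilizable} if it is not isotopic, in its category, to a stabilization. Every Legendrian link $\Lambda$ is obtained from a non-destabilizable one by stabilizations, because the Thurston--Bennequin number $\tb(\Lambda)$ is bounded above in each link type \cite{Be}.

Throughout, $N(L)$ is a tubular neighborhood of $L$ and $M$ is the closure of its complement. A {\em meridional torus} is an embedded torus $T\subset S^3$ which is transverse to $L$ and has $T\cap L\neq\emptyset$. It is {\em essential} if $T\cap M$ is incompressible in $M$. A knot is {\em small} if every closed incompressible surface in $M$ is parallel to $\partial M$.

\subsection{Rectangular diagrams and main results.}

A {\em rectangular diagram}, or arc presentation, is a link diagram made of horizontal and vertical edges, no two collinear, with the vertical edges passing over. Its complexity $c(R)$ is the number of vertical edges. Its elementary moves are cyclic permutations, commutations of neighboring edges whose endpoints do not interleave, stabilizations and destabilizations \cite{D}. A diagram is {\em non-simplifiable} if no sequence of cyclic permutations and commutations makes a destabilization possible.

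Dynnikov proved that the square is the only non-simplifiable diagram of the unknot \cite{D}. Dynnikov and Prasolov conjectured that every link type has only finitely many non-simplifiable diagrams \cite{DP3}. By their work \cite{DP1}, this is equivalent to the finiteness of the set of non-destabilizable Legendrian links in each link type; see also \cite{DP2}. Our main result says that, for a hyperbolic link, only an essential meridional torus can prevent this finiteness.

\begin{thm}\label{main}
Let $L$ be a hyperbolic link with no essential meridional torus.
\begin{itemize}
\item[1.] Up to isotopy, $L$ has only finitely many non-destabilizable Legendrian representatives, and only finitely many non-destabilizable transverse representatives.
\item[2.] $L$ has only finitely many non-simplifiable rectangular diagrams.
\item[3.] There is a finite set of closed braids such that every closed braid representing $L$ can be carried into this set by braid isotopies, exchange moves and destabilizations.
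\end{itemize}
\end{thm}

\begin{cor}\label{small}
The conclusions of Theorem \ref{main} hold for every small knot, and for every connected sum of small knots.
\end{cor}

This covers all two-bridge knots \cite{HT} and all Montesinos knots with three rational tangles \cite{O}. Finiteness also forces the classical invariants to become complete eventually.

\begin{cor}\label{simple}
Let $K$ be a knot as in Theorem \ref{main} or Corollary \ref{small}. There is a number $N$ such that Legendrian representatives of $K$ with $\tb+|\rot|\leq -N$ are determined by $\tb$ and the rotation number $\rot$, and transverse representatives with self-linking number at most $-N$ are determined by that number.
\end{cor}

Part of the argument does not use the hypothesis on tori, and gives the following.

\begin{thm}\label{poly}
For every hyperbolic link $L$ there is a polynomial $p$ such that, for all $N\geq0$, there are at most $p(N)$ Legendrian isotopy classes of representatives of $L$ with $\tb\geq -N$.
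\end{thm}

The general finiteness theorems previously available fix the size of the representative. There are finitely many closed braids of a given link type and braid index, up to exchange moves \cite{BM2}, and finitely many Legendrian knots of a given knot type and $\tb$ \cite{CGH}. Lackenby's polynomial bound on Reidemeister moves for each link type \cite{L3} also proceeds through arc presentations, but concerns sequences of moves that need not be monotonic. To our knowledge, the conclusions of Theorem \ref{main} were known only where they can be read off from a classification. Examples are the unknot \cite{EF}, torus knots and the figure eight knot \cite{EH1}, twist knots \cite{ENV}, and connected sums and certain cables of these \cite{EH2,ELT,CEM}. Some of the cables in \cite{ELT} have non-destabilizable representatives far below the maximal $\tb$.

Our starting point is the method of Colin, Giroux and Honda \cite{CGH}. They make a triangulation Legendrian with as little negative twisting as possible, determine the holonomy of the dividing curves around each tetrahedron, and find that any large twisting is organized along tori. Lemmas \ref{nobypass}--\ref{tori} below adapt this scheme to a $1$-skeleton containing a link whose $\tb$ is unbounded, and we prove them in the form needed. Two further steps give the theorems. We show that the tori must meet $L$ (Proposition \ref{heavy}), and that a compressing disc for them would destabilize the link (\S\ref{proof}). The topological lemmas linking these steps use ideas of Imanishi (see \cite{GLP}) and of Floyd and Oertel \cite{FO}, together with parallelity bundles as in \cite{L2}.

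\section{The spiral machinery.}

\subsection{Convex surfaces.}

All our contact structures are tight. The dividing set of a convex surface $\Sigma$ is denoted by $\Gamma_\Sigma$. We use the following standard facts, for which the general references are \cite{Gi,H1}.

\begin{itemize}
\item[C1.] Let $\Sigma$ be properly embedded in a manifold whose boundary is convex with dividing set $\Gamma$, and let each component of $\partial\Sigma$ cross $\Gamma$. After an isotopy, $\Sigma$ is convex with Legendrian boundary, and the points of $\Gamma$ and $\Gamma_\Sigma$ alternate along $\partial\Sigma$. When we cut along $\Sigma$ and round the corners, each end of a dividing arc is joined to a neighboring end on the other face. The orientation dictates which neighbor. A convex sphere has connected dividing set, and a convex disc has no closed dividing curve.

\item[C2.] (Legendrian realization.) Take disjoint closed curves and proper arcs in $\Sigma$, transverse to $\Gamma_\Sigma$, with the arcs ending at distinct points of $\Gamma$. If every component of their complement meets $\Gamma_\Sigma$, they can be made Legendrian. Along one that crosses $\Gamma_\Sigma$ exactly $m$ times, the contact planes twist by $-m/2$ relative to $\Sigma$.

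\item[C3.] If a convex disc has at least two dividing arcs, an outermost one yields a bypass. Its attaching arc lies on the boundary of the disc and runs through the point of $\Gamma$ which is cut off, ending at the two neighboring points of $\Gamma$. A Legendrian arc which carries a bypass is a stabilization of an arc that agrees with it away from the bypass \cite{EH1}.

\item[C4.] Suppose that attaching a bypass to a convex sphere, along a given arc and from a given side, would leave the dividing set connected. Then this bypass exists in a collar on that side \cite{H2}.

\item[C5.] A tight contact structure on a ball is determined up to isotopy by its boundary foliation. The group of coorientation preserving contactomorphisms of $(S^3,\xi_{std})$ is connected \cite{El}.
\end{itemize}

\subsection{Weighted graphs.}

By a {\em graph} we mean a graph in $S^3$ which contains $L$ and whose vertices have valence $2$ or $3$. Its regular neighborhood $W$ is a union of {\em vertex balls} and {\em tubes} $U_e=D^2\times[0,1]$, one tube for each edge $e$. The handles along $L$ make up $N(L)$. The segments $\{pt\}\times[0,1]$ are {\em vertical}. The {\em exterior} of the graph is the closure of $S^3\setminus W$. Each vertex ball meets $\partial W$ in an annulus or a pair of pants. There we fix two or three disjoint arcs, each joining different boundary circles, with two antipodal endpoints on each circle.

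Let $\Lambda$ be a Legendrian representative of $L$. A {\em realization over $\Lambda$} of the graph is a positive contact structure $\xi$ on $S^3$ such that $(S^3,\xi,L)$ is contactomorphic to $(S^3,\xi_{std},\Lambda)$, the graph is Legendrian, and $W$ is its standard neighborhood. Isotopies preserving each handle are ignored. The dividing set $\Gamma$ of $\partial W$ is the boundary of the ribbon of the graph. We therefore take it to consist of the fixed arcs, together with two parallel helices on each tube.

The {\em weight} $w_e\in\mathbb Z$ is the number of half turns made by the helices on $U_e$, signed so that stabilizing $e$ adds $2$. If $w_e>0$ we identify $U_e$ with
$$\bigl(D^2\times[0,w_e],\ \ker(\cos\pi u\,dx-\sin\pi u\,dy)\bigr)$$
and call $u$ the {\em height}. The vertical segments are then Legendrian. Those on $\partial W$ cross $\Gamma$ at points one unit apart, and a helix climbs by $2$ in one trip around the tube.

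We have two operations on realizations. Error terms $O(1)$ depend on the topological configuration, and not on the contact structure.

\smallskip\noindent
$\mathcal O_1$--{\bf Subdividing and deleting.} We may subdivide an edge at any height, erase a vertex of valence $2$, or delete edges not on $L$. Weights add, up to $O(1)$, when edges are concatenated.

\smallskip\noindent
$\mathcal O_2$--{\bf Adding edges.} Let $\Sigma$ be a convex surface in the exterior, and let $a\subset\Sigma$ be an arc as in C2, with its ends on tubes. Make $a$ Legendrian and attach its standard neighborhood to $W$. This realizes the graph with $a$ added. If $a$ crosses $\Gamma_\Sigma$ exactly $m$ times and the new tube is framed by $\Sigma$, its weight is $m+O(1)$. The old tubes are subdivided at the heights of the endpoints. Several disjoint arcs may be added at once.

\smallskip
We will consider sequences $\xi_n$ of realizations of one graph, over links $\Lambda_n$, together with numbers $t_n\to\infty$. An edge is {\em light} if its weight is $o(t_n)$. We pass to subsequences freely. In particular, when a construction has finitely many possible topological outcomes, we assume the outcome is independent of $n$.

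\begin{lemma}[Light edges]\label{light}
Let $\xi_n$ be realizations of a graph $G'$ over $\Lambda_n$.
\begin{itemize}
\item[a.] Let $a$ be an arc in the exterior, with its ends on light tubes. Suppose that it is parallel to an arc of $\partial W$ which runs only over vertex balls and light tubes. Then $a$ can be added as a light edge.
\item[b.] Suppose that every edge of $G'$ is light and that its exterior is a handlebody. Then any graph obtained by attaching disjoint arcs to $L$ has realizations over $\Lambda_n$ in which every edge is light.
\end{itemize}
\end{lemma}

\pf
For a., the frontier of a neighborhood of the parallelism is a disc $\Sigma$ containing a copy of $a$. After a bounded adjustment, $\partial\Sigma$ crosses $\Gamma$ in $o(t_n)$ points, among them the ends of $a$. So $\Sigma$ has $o(t_n)$ dividing arcs, and $a$ can be isotoped to cross each at most once. Apply $\mathcal O_2$.

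For b., regard the given arcs as proper arcs in the exterior of $G'$. Push them off a spine of this handlebody into a collar of $\partial W$, and project them generically to $\partial W$. Place them at one level of the collar, except for short overpasses at the crossings. Drop a {\em leg}, along a fiber of the collar, from each undercrossing and from both ends of each overpass. We can now add the lower segments and their legs one arc at a time, followed by the overpasses. Each arc, at the moment it is added, is parallel into the boundary of the current exterior, across the rectangle beneath it. So a.\ applies at every step. Finally delete the legs and the edges of $G'$ not on $L$.
\qed

\subsection{Minimal realizations and spirals.}

From now on $L$ is hyperbolic. By a theorem of Hodgson, Rubinstein and Segerman \cite{HRS}, $S^3\setminus L$ has an ideal triangulation with a strict angle structure. We use one property of such triangulations, due to Casson and Lackenby \cite{L1}: {\em a closed normal torus contains no quadrilateral.} (Normal triangles have combinatorial area zero, quadrilaterals have positive area, and the total area is $-2\pi\chi$.)

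Extend the ideal edges radially through $N(L)$ so that they end at distinct points of $L$. Let $G$ be their union with $L$. The truncated $2$-simplices give discs in the exterior of $G$, which we call {\em faces}. They cut this exterior into balls, one for each tetrahedron. We arrange that the boundary of each face meets the tubes in vertical segments and crosses some of the fixed arcs on the vertex balls.

\begin{lemma}[Rebalancing]\label{balance}
There are constants $C_0,C_1$ such that a realization of $G$ with $\sum|w_e|=t$ can be replaced by one over the same $\Lambda$ with all weights at least $-C_0$ and $\sum|w_e|\leq C_1(t+1)$.
\end{lemma}

\pf
The weights along a component $\Lambda^i$ of $\Lambda$ sum to $-2\,\tb(\Lambda^i)$ plus a constant. This sum is bounded below, by Bennequin's inequality.

At a vertex of $G$, replace the end of the ideal edge by a Legendrian arc which first runs once around $\Lambda$. This takes place in a standard neighborhood of the vertex. Turning the vertex ball once about $L$ carries the new graph back to $G$. The net effect is to move two units of weight from one adjacent edge of $L$ to the other, in whichever direction we choose, and to change the weight of the ideal edge by a bounded amount.

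After $O(t+1)$ such moves, all but one of the weights on each component lie in $\{0,1\}$. The remaining weight is then bounded below. Now stabilize each ideal edge of negative weight until its weight is $0$ or $1$.
\qed

Realizations of $G$ over $\Lambda$ exist, since the ideal edges have Legendrian approximations. Let $t(\Lambda)$ be the least value of $\sum|w_e|$ among those with all weights at least $-C_0$. A realization which attains it is {\em minimal}. In a realization of any graph, an edge is {\em long} if its weight is at least $10$.

\begin{lemma}[No bypasses]\label{nobypass}
Let $\Lambda$ be non-destabilizable.
\begin{itemize}
\item[a.] In a realization of any graph over $\Lambda$, no bypass in the exterior is attached along a vertical segment of a long tube of $L$.
\item[b.] In a minimal realization of $G$, the same holds for every long tube.
\end{itemize}
\end{lemma}

\pf
The middle of the core of a tube can be moved onto any vertical segment by a Legendrian isotopy. By C3, such a bypass would exhibit the edge as a stabilization, in the complement of the rest of the graph. For an edge of $L$ this would destabilize $\Lambda$. For an ideal edge it would lower one weight by $2$ and leave the others unchanged.
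\qed

Look at a long tube from the outside, with its axis pointing up. Call the horizontal direction in which its helices climb {\em forward}. We use the same word for the same direction on the boundary of any ball, seen from the outside, once an upward direction has been chosen.

\begin{lemma}[Spirals]\label{spiral}
Let $P$ be a tight ball with convex boundary and dividing circle $\Gamma_P$. Let $\beta\subset\partial P$ be a Legendrian arc which crosses $\Gamma_P$ at $p_1,\dots,p_m$, listed upward, where $m\geq3$. Suppose that no bypass in $P$ is attached along a subarc of $\beta$. Then these points occur on $\Gamma_P$ in the cyclic order
$$p_1,\ p_3,\ p_5,\ \dots,\ p_6,\ p_4,\ p_2 .$$
The arc of $\Gamma_P\setminus\beta$ which leaves $p_i$ in the forward direction arrives at $p_{i+2}$ from the other side of $\beta$, for $i\leq m-2$.
\end{lemma}

\pf
First suppose that $m=3$. Outside a neighborhood of $\beta$, three disjoint arcs in a disc join up the six ends of $\Gamma_P$. There are five ways to do this, and just two of them give a single circle. These two are mirror images. In each, one arc joins $p_1$ to $p_3$, and its ends lie on opposite sides of $\beta$. It leaves $p_1$ forward in one configuration and backward in the other.

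The bypass move from inside $P$ gives three circles in one configuration and one circle in the other. In the latter the bypass exists, by C4. Now a long tube exhibits the forward configuration, and it contains no bypass along a vertical segment. Indeed, the tube embeds in a standard neighborhood of the unknot with $\tb=-1$, which such a bypass would destabilize. So the bypass exists in the backward configuration, and ours is the forward one.

For general $m$, orient $\Gamma_P$ to cross $\beta$ forward at the odd points. By the above, the triple $(p_i,p_{i+2},p_{i+1})$ is positively ordered for odd $i$ and negatively ordered for even $i$. Suppose that $p_1,\dots,p_j$ are in the stated order, with $j\geq3$. The subarcs $p_{j-2}p_{j-1}$ and $p_jp_{j+1}$ of $\beta$ are disjoint chords of the same disc of $\partial P\setminus\Gamma_P$. So $p_{j+1}$ lies in the interval between $p_{j-2}$ and $p_{j-1}$ which contains $p_j$. The order of the triple $(p_{j-1},p_{j+1},p_j)$ then places it between $p_{j-1}$ and $p_j$. This completes the induction.
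\qed

We now turn this into a numerical statement. Take disjoint convex discs in the exterior of a graph, whose boundaries meet the long tubes in vertical segments, called {\em sides}. The sides cut the boundary annuli of these tubes into {\em strips}. Consider only tubes to which Lemma \ref{nobypass} applies. Say that a dividing arc of a disc {\em ends on a side} if it ends between two points of $\Gamma$ on that side.

By C3, no dividing arc has both ends on the same side. The arcs joining a given pair of sides are therefore consecutive. We call such a family a {\em band}. When the heights on its two sides are measured in compatible directions, every arc of a band $b$ changes the height by the same amount $d_b$. Crossing the band the other way changes the height by $-d_b$.

Let $P$ be a ball cut off from the exterior by the discs. A {\em circuit} on $\partial P$ is a cyclic sequence of distinct strips, each joined to the next by a band. Choose an upward direction along the circuit, replacing $u$ by $-u$ on some strips if necessary, and traverse the circuit forward. Let $\theta_\sigma$ be the fraction of the circumference of its tube which the strip $\sigma$ occupies. The {\em pitch} of the circuit is
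\begin{equation}\label{pitch}
h=\sum_{b}(d_b+1)-2\sum_\sigma\theta_\sigma .
\end{equation}

\begin{lemma}[Pitch]\label{two}
If some arc of $\Gamma_P$ follows a circuit once around, then $h=2$.
\end{lemma}

\pf
We show that $h$ is the height gained by this arc, which is $2$ by Lemmas \ref{nobypass} and \ref{spiral}. Each band contributes $d_b$. Seen from outside $P$, a strip is seen from inside its tube, so it contributes $-2\theta_\sigma$. There are two corners for each band, and by C1 all corners contribute the same amount $\pm\frac12$. To find the sign, consider the prism $[-1,1]^2\times\mathbb R$ with the contact form of a tube. Its four faces have horizontal dividing arcs, and rounding its four corners produces the helices of a tube, which climb by $2$. So each corner contributes $+\frac12$.
\qed

\subsection{Plaques and tori.}\label{limit}

Let $\Lambda_n$ be non-destabilizable representatives of $L$ with $t_n=t(\Lambda_n)\to\infty$. Choose minimal realizations $\xi_n$ of $G$ and make the faces convex. All but boundedly many dividing arcs of the faces lie in bands, and the number of bands is bounded.

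Divide all heights by $t_n$ and pass to a subsequence. We may assume that the set of long edges is constant, that $w_e/t_n\to\kappa_e\geq0$, and that the rescaled heights of the extreme arcs of each band converge. Then $\sum\kappa_e=1$. Call $e$ {\em heavy} if $\kappa_e>0$, and in that case write $U_e=D^2\times I_e$ with $I_e=[0,\kappa_e]$. The other edges are light.

Discard the bands whose rescaled width tends to zero. Each remaining band becomes a rectangle in a face, foliated by arcs. It defines an isometry between subintervals of two heavy sides. These subintervals partition every heavy side.

\begin{lemma}[Closing up]\label{close}
Let $P$ be one of the balls cut off by the faces. With finitely many exceptions, the horizontal arcs in the heavy strips and the arcs of the bands join up on $\partial P$ into closed curves that cross each strip at most once. These curves fill finitely many annuli. Each annulus follows a circuit whose pitch for $\xi_n$ is $2$, for all large $n$.
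\end{lemma}

\pf
First fix $n$. Apply Lemma \ref{spiral} to the vertical core $\beta$ of a long strip. Call the arc of $\Gamma_P$ from $p_i$ to $p_{i+2}$ a {\em turn} of that strip. Together with a segment of $\beta$, a turn forms a simple closed curve in the sphere $\partial P$. So its algebraic intersection number with the core $\beta'$ of any other long strip is $0$ or $\pm1$.

By Lemma \ref{spiral} for $\beta'$, successive crossings of $\Gamma_P$ with $\beta'$ have the same direction, with two exceptions. The turns of $\beta$ have disjoint interiors. Hence all but boundedly many of them cross each other long strip at most once.

Now let $s$ be the number of long strips. Start at a point $x$ of a heavy strip and follow the limiting arcs forward for $s$ steps. For all but finitely many $x$ we avoid the edges of the bands. For large $n$, the turns starting at rescaled height near $x$ follow the same bands, and there are unboundedly many such turns. One of them therefore crosses no strip twice, and returns to the starting strip two units higher. So the limiting curve closes up, and it follows a circuit of pitch $2$ by Lemma \ref{two}. There are finitely many circuits, and the curves following a given one fill an annulus.
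\qed

Let $\tau$ run over these annuli, in all the balls, and let $y_\tau>0$ be the width of $\tau$. Span the curves of each annulus by a product family of discs in its ball, with the interiors of distinct families disjoint. We call these discs {\em ball plaques}, and we call the discs $D^2\times\{x\}$ of the heavy tubes {\em tube plaques}.

The vector $y=(y_\tau)$ satisfies the {\em matching equations}: for each band, the annuli passing over it on one side of the face have the same total width as those on the other side. Given any positive solution $y'$, we can rebuild the families of plaques in the same order with widths $y'$. If $y'$ is integral, the plaques at heights in $\mathbb Z+\frac12$ form a closed embedded surface $X(y')\subset S^3$. It is transverse to $L$, and it meets $L$ exactly when some edge of $L$ is heavy. Positive integral solutions exist, since the equations have integer coefficients.

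\begin{lemma}[Tori]\label{tori}
Every component of every $X(y')$ is a torus.
\end{lemma}

\pf
Let $T$ be a component with $V$ tube plaques, $E$ arcs in faces and $F$ ball plaques. A coorientation of $T$ gives an upward direction at each plaque. Fix a large $n$, and sum (\ref{pitch}) for $\xi_n$ over the circuits followed by the $F$ ball plaques. Each of the $E$ arcs is traversed once in each direction, so the terms $d_b$ cancel. The strips around each tube plaque have total fraction $1$. Hence $2F=2E-2V$, which says that $\chi(T)=0$.
\qed

\begin{prop}\label{heavy}
Some edge of $L$ is heavy.
\end{prop}

\pf
Suppose not. Then the ball plaques meet only ideal edges, and by Lemma \ref{close} they are normal triangles and quadrilaterals. Thus $X(y')$ is a closed normal surface. By Lemma \ref{tori} it has no quadrilaterals. The matching equations now say that all the triangles at the $i$-th cusp have the same width $s_i\geq0$. An ideal edge joining cusps $i$ and $j$ has $\kappa_e=s_i+s_j$. We will contradict minimality by realizing $G$ with every edge light.

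Consider each cusp $i$ with $s_i>0$. On every end of an ideal edge at this cusp, mark a height at distance $(s_i+o(1))t_n$ from the cusp. Keep two marks on the same edge in their natural order. In every face, cut off each corner at this cusp by an arc whose ends are within $O(1)$ of the marked heights. Such an arc can be taken to run along the edge of a band, crossing $o(t_n)$ dividing arcs. Add all these arcs by $\mathcal O_2$, and delete the segments of ideal edges between them and the cusp.

In the resulting graph every edge is light. The new edges at the $i$-th cusp form the $1$-skeleton of a triangulated torus $T_i$, with its vertices split into trivalent ones. The collar between $T_i$ and the corresponding component of $\partial N(L)$ has interior disjoint from the graph.

In this collar take an annulus $\Sigma=(\text{meridian})\times[0,1]$, properly embedded in the exterior of the graph, and make it convex. Its inner boundary crosses $\Gamma$ twice. We take its outer boundary to cross $\Gamma$ a positive number of times, which is $o(t_n)$.

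Some dividing arc joins the two boundary circles of $\Sigma$. Otherwise a core of $\Sigma$ would miss $\Gamma_\Sigma$, and C2 would produce a Legendrian meridian with $\tb=0$, contradicting tightness. So $\Gamma_\Sigma$ consists of $o(t_n)$ arcs. After a suitable power of the Dehn twist of $\Sigma$, a fixed spanning arc crosses $\Gamma_\Sigma$ only $o(t_n)$ times. This Dehn twist extends to a diffeomorphism of $S^3$ supported inside the collar. Changing $\xi_n$ by that diffeomorphism, we can add the fixed spanning arc as a light edge.

Do this in each collar. The exterior of the resulting graph is a handlebody. Indeed, the triangles of the $T_i$ and the remaining parts of the faces cut it into balls and copies of $(\text{one-holed torus})\times[0,1]$. By Lemmas \ref{light}b and \ref{balance}, $t(\Lambda_n)=o(t_n)$. This is absurd.
\qed

\subsection{Small compressing discs.}

The vector $y$ may be irrational, so its plaques need not close up into tori. The next lemma compares $y$ with a nearby integral solution. It applies only to subsurfaces of bounded size, and the two lemmas after it show that such subsurfaces are enough to detect compressibility.

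Two plaques are {\em adjacent} if they share an arc of their boundaries. Distances in $X(y')$ are measured by chains of adjacent plaques. Each plaque has boundedly many neighbors.

\begin{lemma}[Transfer]\label{transfer}
For every $R$ there is a positive integral solution $y'$ with the following property. Let $Z\subset X(y')$ be a connected union of at most $R$ plaques. Then an isotopy of $S^3$, preserving $G$ and all the handles and faces, carries $Z$ to a union $Z_0$ of plaques for $y$. These lie in the interiors of the corresponding families. Moving them all a small distance to one side sweeps out an embedded product whose levels are unions of plaques for $y$.
\end{lemma}

\pf
Add to $Z$ the tube plaques adjacent to its ball plaques, and let $x$ be the height of one tube plaque. The height of every other one is $\pm x$ plus an integral linear form in $y'$. The sign is determined by a coorientation of $Z$.

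The conditions that the loops in $Z$ close up are linear equations in $y'$. The conditions that the plaques lie inside their families, and in a given order along each tube, are strict linear inequalities in $x$ and $y'$. All the coefficients are bounded in terms of $R$. Eliminating $x$, we see that whether these conditions can be satisfied depends only on the signs of finitely many integral linear forms in $y'$. This list of forms depends only on $R$.

Rational points are dense in the smallest rational subspace containing $y$. So there is a positive rational solution at which each of these forms has the same sign ($+$, $-$ or $0$) as at $y$. Let $y'$ be an integral multiple of it. The conditions describing $Z$ then hold for $y$ on an open interval of values of $x$. Finally, the families of the plaques and their order along the tubes determine the surface up to an isotopy of the stated kind.
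\qed

\begin{lemma}[Density]\label{dense}
There is an $r$ such that, if $R$ is large enough and $y'$ is as in Lemma \ref{transfer}, then in each component of $X(y')$ that meets $L$, every plaque is within distance $r$ of a plaque meeting $L$.
\end{lemma}

\pf
Let $\widetilde I$ be the set of one-sided points $x^\pm$ of the intervals $I_e$, with the order topology on each interval. This space is compact, and the bands act on it as homeomorphisms between open and closed intervals $[a^+,b^-]$. Let $\Omega_k$ be the set of points which can be carried, by at most $k$ bands, to an interval belonging to an edge of $L$. It is a finite union of intervals $[a^+,b^-]$. The set $\Omega=\bigcup_k\Omega_k$ is open and invariant. We claim that it is closed.

Consider the maximal intervals of $\Omega$. Finitely many of them contain an endpoint of a band, and we call these special. The intervals belonging to edges of $L$ are special. A band which meets a non-special maximal interval carries it onto another maximal interval of the same length. So every maximal interval has the length of a special one, and there are only finitely many.

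It follows that $\overline\Omega\setminus\Omega$ is a finite invariant set. For small $\epsilon$, the union of the one-sided $\epsilon$-intervals at its points is invariant and misses the edges of $L$. This union is therefore disjoint from $\Omega$. Hence $\overline\Omega\setminus\Omega$ is empty, proving the claim.

By compactness, $\Omega=\Omega_k$ for some $k$. Suppose that a tube plaque of $X(y')$ could be joined to $L$ by $k+1$ arcs in faces, and by no fewer. Transferring a bounded neighborhood of it by Lemma \ref{transfer} would give a point of $\Omega_{k+1}\setminus\Omega_k$. So there is no such plaque, and we may take $r=2k+1$.
\qed

A {\em compressing disc} for $X\cap M$ is a disc in $M$ which meets $X$ exactly in its boundary, this being a curve that bounds no disc in $X\cap M$.

\begin{lemma}[Small compressions]\label{compress}
For every $r$ there is an $\ell$ with the following property. Let $X$ be a union of components of some $X(y')$ in which every plaque is within distance $r$ of a plaque meeting $L$. If $X\cap M$ has a compressing disc, then it has one whose boundary meets at most $\ell$ plaques.
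\end{lemma}

\pf
In this proof ``bounded'' means bounded in terms of $r$, independently of $X$. Cut $S^3$ along $X$. The pieces of tubes and balls lying between consecutive plaques of $X$ in the same family fit together into an interval bundle $J$, which $L$ meets in fibers. Let $Y$ be the closure of the rest. Write $\partial_hJ$ and $\partial_hY$ for the parts of their boundaries which lie on $X$. Then $\partial_hY$ contains at most two plaques from each family.

If a component of $J$ misses $L$, each of its plaques is within distance $r$ of $\partial_hY$. Move all such components from $J$ to $Y$. Now $\partial_hY$ still has a bounded number of plaques, and every component of $\partial_hJ$ meets $L$.

Let $\mathcal Z$ consist of the plaques within distance $2r+1$ of $\partial_hY$, together with the plaques facing these across a fiber of $J$. This set has bounded size. Suppose, for a contradiction, that no compressing disc has its boundary in a small neighborhood of $\mathcal Z$. Let $\mathcal A=J\cap Y$, which is a union of vertical annuli.

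We first arrange that no curve of $\partial\mathcal A$ bounds a disc in $X\cap M$. Suppose that one boundary curve of an annulus $A\subset\mathcal A$ does. Then so does the other, by our supposition. These discs miss $L$, so they are components of $\partial_hY$. With $A$ they form a sphere, which bounds a ball in the irreducible manifold $M$. Since each component of $J$ and of $X$ meets $L$, this ball is a component of $Y$. It has the form $D^2\times[0,1]$, and we add it to $J$. We repeat this as often as necessary.

Now choose a compressing disc $D$ transverse to $\mathcal A$, with $D\cap\mathcal A$ having as few components as possible. Innermost circle and outermost arc surgeries show that none of these components is inessential in $\mathcal A$. There is no circle essential in $\mathcal A$ either. For an innermost such circle in $D$ would give a compressing disc bounded by a curve of $\partial\mathcal A$.

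The intersection is not empty. The disc $D$ cannot lie in $Y$, by our supposition, and it cannot lie in $J$, since $\partial_hJ\cap M$ is $\pi_1$-injective in $J\cap M$. So $D\cap\mathcal A$ consists of spanning arcs of $\mathcal A$, which we take to be fibers. An outermost one cuts off a disc $D'\subset D$. A fiber of $J$ is not homotopic into $\partial_hJ$ relative to its endpoints, so $D'\subset Y$.

Join this fiber to a fiber on $\partial N(L)$ by an embedded vertical rectangle in $J\cap M$. We can keep its horizontal sides in $\mathcal Z$, as follows. Start along any path in $\partial_hJ$ toward $L$. If it reaches distance $r+1$ from $\partial_hY$, finish from there by a chain of length at most $r$.

The union of $D'$ and the rectangle is a disc $D''$. Its boundary consists of an arc $\gamma\subset X$ and a spanning arc of an annulus $B\subset\partial N(L)$ lying between two circles of $X\cap\partial N(L)$. The frontier of a neighborhood of $B\cup D''$ is a disc. Its boundary encloses $\gamma$ and these two circles. This curve cuts a twice punctured disc off a torus, so it bounds no disc in $X\cap M$. It lies in a small neighborhood of $\mathcal Z$, which is the contradiction we wanted.
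\qed

\section{Proof of Theorem \ref{main}.}\label{proof}

We first record that the complexity $t$ controls the number of Legendrian links.

\begin{lemma}[Counting]\label{count}
The number of non-destabilizable representatives $\Lambda$ of a hyperbolic link $L$ with $t(\Lambda)\leq t$ is bounded by a polynomial in $t$.
\end{lemma}

\pf
Take a minimal realization. There are polynomially many choices for the weights, and two for the signs of the regions of $\partial W\setminus\Gamma$. In a face, the dividing arcs end on boundedly many sides of long tubes, or at boundedly many other points. No arc joins a side to itself. So the dividing set is determined by the number of arcs joining each pair of these sides and points, which again leaves polynomially many choices. The faces cut the exterior of $G$ into balls. By Giroux's flexibility theorem \cite{Gi} and C5, these data determine $\Lambda$ up to Legendrian isotopy.
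\qed

The main step is the following proposition.

\begin{prop}\label{essential}
If $t(\Lambda)$ is unbounded on the non-destabilizable representatives of a hyperbolic link $L$, then $L$ has an essential meridional torus.
\end{prop}

\pf
Suppose that there is no essential meridional torus. Take $\Lambda_n$, $\xi_n$ and $y$ as in \S\ref{limit}.

\smallskip\noindent
\underline{Step-1: A small compression.}
Take $r$ from Lemma \ref{dense}, and then $\ell$ from Lemma \ref{compress}. Choose $R$ large enough for Lemma \ref{dense}, and larger than the size of the $(2r+1)$-neighborhood of any $\ell$ plaques. Take $y'$ from Lemma \ref{transfer}. Let $X$ be the union of the components of $X(y')$ that meet $L$.

By Proposition \ref{heavy} and Lemma \ref{tori}, $X$ is a non-empty union of meridional tori. None is essential, so an innermost circle argument gives a compressing disc $D$ for $X\cap M$. By Lemma \ref{compress} we may assume that $c=\partial D$ meets at most $\ell$ plaques. Let $Z$ be the $(2r+1)$-neighborhood of these plaques.

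\smallskip\noindent
\underline{Step-2: A subsurface touching $N(L)$.}
Cut the torus containing $c$ along $c$. For each side of $c$, the adjacent component either meets $L$ or is a one-holed torus missing $L$. The first alternative holds for at least one side.

A component which misses $L$ lies in $Z$, by Lemma \ref{dense}. In a component which meets $L$, we can join the given side of $c$ to $\partial N(L)$ by an arc in $Z$. To do so, follow any path toward $L$, and if it reaches distance $r+1$ from the plaques meeting $c$, finish by a chain of length at most $r$. If there are two such arcs we make them disjoint, by diverting the second to run alongside the first from the point where they first meet.

Let $S$ be a regular neighborhood in $Z\cap M$ of the union of $c$, these arcs, and the one-holed torus missing $L$ if there is one. Then $S$ is an annulus or a one-holed torus. Each boundary component $c_i$ is parallel to $c$ in $S$. It consists of one short arc $\sigma_i\subset\partial N(L)$ and one arc $a_i$ properly embedded in $M$. Choose disjoint arcs $b_1,\dots,b_k\subset S$, with their ends on the $\sigma_i$, which cut $S$ into a disc. Here $k$ is $1$ or $2$. We may assume that the $a_i$ and $b_j$ miss the tubes of the ideal edges.

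By Lemma \ref{transfer}, we may move $Z$, $S$ and $D$ so that $Z=Z\times\{0\}$ in a thin product $Z\times[0,1]$ of plaques for $y$. We take the product on the side opposite to $D$, and so thin that $D$ meets it only in $c$. Let $\delta>0$ be its width. All these objects are now fixed, and we let $n\to\infty$. For $\xi_n$, each piece of a tube in $Z\times[0,1]$ has weight $(\delta+o(1))t_n$.

\smallskip\noindent
\underline{Step-3: The arcs at the two ends of the product are light.}
For each tube plaque in or adjacent to $Z\times\{0,1\}$, at rescaled height $x$, mark the height $xt_n$ on its tube. For each side of a ball plaque of $Z\times\{0,1\}$ that lies in a face, take an arc in that face whose ends are within $O(1)$ of the two marked heights. In the limit this arc is a leaf of a band, so it can be chosen to cross $o(t_n)$ dividing arcs. Add all these arcs by $\mathcal O_2$. Subdivide the old tubes just above and just below each cluster of new vertices.

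Each ball plaque of $Z\times\{0,1\}$ is now a disc in the exterior whose boundary runs only over vertex balls and light tubes. The arcs $a_i\times\{0,1\}$ and $b_j\times\{0,1\}$ are unions of finitely many segments across these discs. Add the segments as light edges, by Lemma \ref{light}a. Consecutive segments are connected by pieces of the light edges in the faces. Keep these pieces, and delete all other edges not on $L$.

We obtain realizations over $\Lambda_n$ of the graph
$$G'=L\ \cup\ \bigcup_i\bigl(a_i\times\{0,1\}\bigr)\ \cup\ \bigcup_j\bigl(b_j\times\{0,1\}\bigr).$$
The edges off $L$ are light. So are the edges of $L$ within each cluster of vertices.

\smallskip\noindent
\underline{Step-4: Comparing pitches.}
Make the rectangles $a_i\times[0,1]$ and $b_j\times[0,1]$ convex in the exterior of $G'$. Each has two vertical sides on $N(L)$, each of which crosses $\Gamma$ in $(\delta+o(1))t_n$ points. The rest of its boundary crosses $\Gamma$ in $o(t_n)$ points. By Lemma \ref{nobypass}a, all but $o(t_n)$ of its dividing arcs form one band between the vertical sides. Measuring heights from $Z\times\{0\}$, we see that this band changes the height by $o(t_n)$.

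Consider any circuit made of these bands and of strips in the $\sigma_i\times[0,1]$. For large $n$, a dividing arc starting at the middle height follows it once around. By Lemma \ref{two}, the circuit has pitch $2$ if it lies on the boundary of a ball cut off by convex discs. We exhibit such balls in two ways.

First, let $S_i\subset S$ be an annulus which has $c_i$ as one boundary component, contains $c$ in its interior, and meets $N(L)$ only in $\sigma_i$. The union $Q_i$ of the solid torus $S_i\times[0,1]$ with a neighborhood of $D$ is a ball in $M$. Its boundary consists of $c_i\times[0,1]$ and two discs. Make these two discs convex in the exterior of the subgraph $L\cup(a_i\times\{0,1\})$. The strip $\sigma_i\times[0,1]$ and the band in $a_i\times[0,1]$ form a circuit on $\partial Q_i$. Therefore
\begin{equation}\label{Q}
(d_{a_i}+1)-2\theta_{\sigma_i}=2 .
\end{equation}

Second, cut $S\times[0,1]$ along the rectangles $b_j\times[0,1]$. The result is a ball $P_0$ in the exterior of $G'$, and we make its top and bottom discs convex. The circuit around $P_0$ crosses each $a_i\times[0,1]$ once. It does so in the same direction as in (\ref{Q}), since $P_0$ and $Q_i$ lie on the same side of this rectangle. It crosses each $b_j\times[0,1]$ once in each direction. Its strips together make up the $\sigma_i\times[0,1]$. So its pitch is
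$$\sum_i\bigl((d_{a_i}+1)-2\theta_{\sigma_i}\bigr)+2k\ =\ 2\,|\partial S|+2k\ \geq\ 4 ,$$
where $|\partial S|$ is the number of boundary components of $S$. But the pitch is $2$. This contradiction proves the proposition.
\qed

We can now establish the three statements of the theorem.

\smallskip\noindent
\underline{Legendrian and transverse links}--The Legendrian assertion follows from Proposition \ref{essential} and Lemma \ref{count}. Every transverse link is the positive push-off of a Legendrian link. Negative Legendrian stabilization does not change the push-off, and positive stabilization stabilizes it \cite{EFM}. So a non-destabilizable transverse link is the push-off of a non-destabilizable Legendrian link. This proves statement 1.

\smallskip\noindent
\underline{Rectangular diagrams}--A rectangular diagram $R$ of $L$ determines a Legendrian representative $\Lambda_R$ of $L$ and a Legendrian representative $\Lambda'_R$ of its mirror image. Dynnikov and Prasolov \cite{DP1} prove that $R$ is non-simplifiable if and only if both are non-destabilizable. Moreover,
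$$c(R)=-\tb(\Lambda_R)-\tb(\Lambda'_R).$$
The mirror image of $L$ also satisfies our hypotheses. So statement 1 bounds the complexity of a non-simplifiable diagram, which proves statement 2.

\smallskip\noindent
\underline{Closed braids}--A rectangular diagram determines a closed braid, obtained by making every horizontal edge run forward around a cylinder. Every closed braid arises in this way. Cyclic permutations and commutations change this braid by braid isotopies and exchange moves. A destabilization of the diagram changes it by these moves and at most one braid destabilization \cite[\S3.3]{D}, \cite{NT}. The closed braids of the finitely many non-simplifiable diagrams therefore form a set as required in statement 3.
\qed

\section{Consequences.}

\subsection{Proof of Corollary \ref{small}.}

Statements 2 and 3, and the transverse assertion, were deduced from Legendrian finiteness for a link and its mirror image. So it is enough to prove Legendrian finiteness.

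A small knot is trivial, a torus knot, or hyperbolic. The first two cases are covered by \cite{EF} and \cite{EH1}. If the meridian of a knot in $S^3$ is the boundary slope of an essential surface, then its exterior contains a closed essential surface \cite[Theorem 2.0.3]{CGLS}. So a small hyperbolic knot has no essential meridional torus, and Theorem \ref{main} applies.

Every Legendrian representative of a connected sum is a connected sum of Legendrian representatives of the summands \cite{EH2}. If it is non-destabilizable, then so are they. This gives the result for sums.
\qed

\subsection{Proof of Corollary \ref{simple}.}

Let $\Lambda_1,\dots,\Lambda_m$ be the non-destabilizable Legendrian representatives of $K$. By the theorem of Fuchs and Tabachnikov \cite{FT}, they have a common stabilization $\Lambda_*$. Any representative $\Lambda$ is obtained from some $\Lambda_i$ by $a$ positive and $b$ negative stabilizations. These lower $\tb-\rot$ by $2a$ and $\tb+\rot$ by $2b$.

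If $\tb+|\rot|$ is sufficiently negative, then $a$ and $b$ are both large. In that case $\Lambda$ is a stabilization of $\Lambda_*$, and so it is determined by $\tb$ and $\rot$. The positive push-off of $\Lambda$ has self-linking number $\tb-\rot$. If this is sufficiently negative, then $a$ is large. The push-off is then a stabilization of the push-off of $\Lambda_*$, and so it is determined by its self-linking number.
\qed

\subsection{Proof of Theorem \ref{poly}.}

We claim that there is a constant $C$ such that
$$t(\Lambda)\leq C\,(|\tb(\Lambda)|+1)$$
for every non-destabilizable representative $\Lambda$. If not, there is a sequence with $t_n\to\infty$ and $\tb(\Lambda_n)=o(t_n)$. In a minimal realization the weights on $L$ are bounded below, and their sum is $-2\,\tb(\Lambda_n)$ plus a constant. So every edge of $L$ is light, contradicting Proposition \ref{heavy}.

Since $\tb$ is bounded above, Lemma \ref{count} now gives a polynomial bound on the number of non-destabilizable representatives with $\tb\geq-N$. Every representative with $\tb\geq -N$ is obtained from one of these by $O(N+1)$ stabilizations. The result depends only on how many of each sign are applied to each component, which leaves polynomially many possibilities.
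\qed

\subsection{Final remarks.}

For each link $L$ covered by Theorem \ref{main} or Corollary \ref{small}, monotonic simplification is a recognition algorithm. One simplifies a given rectangular diagram as far as possible, in any order, and compares the result with a finite table. Likewise, the moves of \cite{BM3} other than destabilizations and exchange moves are needed only after a closed braid of $L$ has been reduced to one of finitely many.

Our proof is by compactness, and we have not extracted an explicit bound on the size of the table. Nor have we proved the conjecture of \cite{DP3} in general. We make no finiteness claim for hyperbolic links which contain an essential meridional torus, where we obtain only Theorem \ref{poly}, or for satellite links beyond the sums in Corollary \ref{small}.

\end{document}
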